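\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\prf}{\noindent{\bf Proof.}\quad}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\,d{\rm vol}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Superdiffusion of the Heisenberg magnets on complex Grassmannians and their scaling limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper proves that the integrable lattice Heisenberg magnets with spins in a complex Grassmannian have dynamical exponent $3/2$ in equilibrium, for every Grassmannian, and it constructs their scaling limits. For the symmetry group $SU_N$ with $N\ge3$ these limits form a continuum. The exponent is therefore universal although the limit is not.

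The starting point is Jurdjevic's description of Heisenberg's magnetic equation as a Hamiltonian motion of curves ([13]). There the spin is the unit tangent, the total spin is the moment map, and the equation belongs to a family of commuting flows. Since the curve is the primitive of the spin, the amount of spin that crosses a point is the displacement of that point. The problem of spin transport in equilibrium thus asks how far a random curve moves.

The magnets are defined as follows. A spin is a subspace $S$ of $\C^N$, identified with its orthogonal projector, and $S^\circ$ is its traceless part. Fix dimensions $0<k_1,k_2<N$ and distinct points $\zeta_1=a_1+ib_1$, $\zeta_2=a_2+ib_2$ of the upper half plane. The horizontal edges of the lattice $\mathbb Z_+^2$ carry spins of dimension $k_1$, and the vertical edges carry spins of dimension $k_2$. If $S$ and $V$ are on the lower and left sides of a square, then the upper and right sides carry
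\begin{equation}\label{rule}
\begin{gathered}
S'=MSM^{-1},\qquad V'=MVM^{-1},\\
M=a_1-a_2+ib_1(2S-I)+ib_2(2V-I).
\end{gathered}
\end{equation}
In equilibrium the spins on the two axes are independent and uniformly distributed. Because $b_1S+b_2V=b_1S'+b_2V'$, there is a surface $\gamma(n,m)$ of traceless Hermitian matrices, with $\gamma(0,0)=0$, whose horizontal increments are $b_1S^\circ$ and whose vertical increments are $-b_2V^\circ$. Its rows are the successive positions of a moving polygon.

For $N=2$ this is the discrete filament equation of ([18]) and the magnet of ([15]). For $k_1=k_2$ and $b_1=b_2$ it is the Grassmannian magnet of Krajnik, Ilievski and Prosen ([14]), and $\gamma(n,n)$ is the spin transferred across one bond of their circuit.

Let $\ell_j=b_j^2k_j(N-k_j)/N$, and put
\begin{equation}\label{pq}
p=a_1-a_2,\qquad q=\frac{b_1(N-2k_1)-b_2(N-2k_2)}{N}.
\end{equation}
The main result is that, for $m\ell_2=R^3t$ and $n\ell_1=R^3t+R^2\ell$ up to rounding,
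\begin{equation}\label{intro}
R^{-1}\gamma(n,m)\longrightarrow\cX(\ell,tp,tq)\qquad(R\to\infty)
\end{equation}
in the sense of finite dimensional distributions. The field $\cX$ depends only on $N$, and it is a deterministic function of its initial slice, which is a matrix Brownian motion (Theorem \ref{limit}). If $(p,q)\ne(0,0)$, the variance of the transferred spin is asymptotic to a positive multiple of $t^{2/3}$, and the spin correlation function spreads on the scale $t^{2/3}$. If $p=q=0$ the transfer is $o(t^{1/3})$. Different pairs $(p,q)$ give different limits, while a change of units only multiplies $(p,q)$ by a positive number (Corollary \ref{cor}). The number $q$ comes from the cubic invariant of $SU_N$ and is absent for $N=2$.

The exponent $3/2$ was observed numerically for classical spins on the sphere in ([5]) and ([15]), and was explained by a kinetic theory of large solitons in ([10]) and ([6]). Its independence of the symmetry group, known as superuniversality, was conjectured in ([14]) and ([12]). The lower bounds of ([11]), evaluated by the Bethe ansatz, show that the diffusion constant diverges but give no exponent. No proof of the exponent seems to have been published. Rigorous current variances of order $t^{2/3}$ are known for stochastic systems such as the exclusion process ([2]), where monotone couplings are available. The equilibrium fluctuations of the Toda lattice are treated in ([1]), and they are diffusive.

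The proof rests on an exact formula for the flux of solitons (Theorem \ref{flux}). It shows that the growth rates of the transfer matrix, as functions of the spectral parameter, satisfy the linearized Toda system of $SU_N$ on the hyperbolic plane, up to a noise that is controlled by inserting one soliton. The formula is modelled on Mecke's formula for Poisson processes ([16]), and it is used as in Stein's method for concentration ([3]). The factorization of loops comes from ([20]) and ([9]). The invariance of the equilibrium measure is a Burke property of the kind studied in ([4]).

The law of $\cX$ is not computed. In particular it remains open whether its two-point function is that of the Kardar--Parisi--Zhang equation, as the simulations in ([14]) and ([19]) suggest. Other symmetric spaces, other equilibrium states and quantum chains are not treated.

Section 2 introduces the Darboux transformations of random polygons, and Section 3 states the theorems. The flux formula is derived in Section 4. Section 5 deduces the exponent from it, and Section 6 constructs the limit.

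\section{Random polygons and their Darboux transformations}

\subsection{Notations and the exchange relation}

The image of a subspace $P$ under a matrix $A$ is written $A[P]$. A random subspace or flag is called uniform if its law is invariant under $U_N$. The letters $c,C$ denote positive constants that depend only on $N$ and on data declared fixed.

For $\zeta=a+ib$ with $b>0$ let
\[
E_{\zeta,P}(z)=I-P+\frac{z-\zeta}{z-\bar\zeta}\,P .
\]
Then $E_{\zeta,P}(\bar z)^*=E_{\zeta,P}(z)^{-1}$, and $E_{\zeta,P^\perp}$ is a scalar multiple of $E_{\zeta,P}^{-1}$. Suppose that $G(z)$ is holomorphic and invertible near $\zeta$, and that $P'=G(\zeta)[P]$. Then $\tilde G=E_{\zeta,P'}GE_{\zeta,P}^{-1}$ is holomorphic at $\zeta$, and at that point
\begin{equation}\label{block}
\tilde G=P'GP+(I-P')G(I-P)+2ib\,(I-P')(\partial_zG)P .
\end{equation}

\begin{lemma}\label{exchange}
Let $\zeta\neq\zeta_1$, $P'=E_{\zeta_1,S}(\zeta)[P]$ and $S'=E_{\zeta,P}(\zeta_1)[S]$. Then
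\begin{equation}\label{ex}
E_{\zeta,P'}E_{\zeta_1,S}=E_{\zeta_1,S'}E_{\zeta,P},
\end{equation}
and the map $(S,P)\mapsto(S',P')$ preserves the product of the uniform measures.
\end{lemma}

\prf The matrix $E_{\zeta,P'}E_{\zeta_1,S}E_{\zeta,P}^{-1}E_{\zeta_1,S'}^{-1}$ is regular at $\zeta$ and at $\zeta_1$ by the preceding remark, and it has determinant one. By reflection it is regular at $\bar\zeta$ and $\bar\zeta_1$. Hence it equals $I$. The coefficient of $1/z$ in (\ref{ex}) gives $b_1S-bP=b_1S'-bP'$.

Two projectors split $\C^N$ into orthogonal invariant blocks of dimension at most two, and the map respects these blocks. In a block where both have rank one, the determinant of $b_1S-bP$ determines their angle. So the map preserves each $U_N$-orbit of pairs. Being equivariant, it preserves the invariant measure of each orbit. \qed

For $\zeta=\zeta_2$ and $P=V^\perp$ this map is (\ref{rule}). Indeed, $M$ acts on $S$ and on $S^\perp$ as scalar multiples of $E_{\zeta,P}(\zeta_1)$ and $E_{\zeta,P}(\bar\zeta_1)$, and it commutes with $b_1S+b_2V$.

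A row is a sequence $S=(S_n)_{n\in\mathbb Z}$ of subspaces of dimension $k_1$. Under the measure $\PP$ its terms are independent and uniform. The shift is $(\theta S)_n=S_{n+1}$. Put $L_n(z)=E_{\zeta_1,S_n}(z)$, and call $\psi_n$ a solution at $z$ if $\psi_n=L_n(z)\psi_{n-1}$.

\begin{definition}
Given a row $S$, a point $\zeta\ne\zeta_1$ and a subspace $P$, let $P_0=P$ and $P_n=L_n(\zeta)[P_{n-1}]$ for $n\in\mathbb Z$. The Darboux transform $\tilde S=\cD_{\zeta,P}S$ with carrier $P$ is the row determined by $E_{\zeta,P_n}L_n=\tilde L_nE_{\zeta,P_{n-1}}$.
\end{definition}

It follows that $S=\cD_{\zeta,P^\perp}\tilde S$.

\subsection{The Weyl flags}

For an invertible matrix $A$ and a complete flag $F$, define $\sigma(A,F)\in\R^N$ by requiring that $\sigma_1+\dots+\sigma_j$ be the logarithm of the factor by which $A$ expands complex volume on $F_j$. Then $\sigma(A'A,F)=\sigma(A',A[F])+\sigma(A,F)$. For $\im z>0$ and $z\ne\zeta_1$, the law of $\sigma(L_1(z),F)$ does not depend on $F$. Let $(\beta_1,\dots,\beta_N)$ be its mean, and define
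\[
\begin{aligned}
F_j^+(z)&=\{\psi_0:\ \limsup_{n\to\infty}n^{-1}\log|\psi_{-n}|\le-\beta_j\},\\
F_j^-(z)&=\{\psi_0:\ \limsup_{n\to\infty}n^{-1}\log|\psi_{n}|\le\beta_{N+1-j}\}.
\end{aligned}
\]
These are Borel functions of $(z,S)$. If two rows satisfy $G_nL_n=\tilde L_nG_{n-1}$ at $z$, with $G_n^{\pm1}$ bounded, then $G_0$ carries the subspaces $F_j^\pm$ of the first row to those of the second.

\begin{lemma}\label{weyl}
(a) $\beta_1>\dots>\beta_N$. Almost surely $F^+(z)$ and $F^-(z)$ are complete flags. They are uniform, and they depend only on $(S_n)_{n\le0}$ and $(S_n)_{n\ge1}$ respectively. For every flag $F$, the flags $L_0\cdots L_{-n}[F]$ and $(L_n\cdots L_1)^{-1}[F]$ converge to them in $L^1(\PP)$, locally uniformly in $z$.

(b) Almost surely each projector $P(z)=F_j^\pm(z)$ belongs to $W^{1,1}_{loc}$. The derivative $X=\partial_zP$ is bounded in $L^1(\PP)$ locally uniformly in $z$. It satisfies $X=(I-P)XP$ and, with $P_n=P\circ\theta^n$ and $X_n=X\circ\theta^n$,
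\begin{equation}\label{rec}
X_1L_1P_0=(I-P_1)\big((\partial_zL_1)P_0+L_1X_0\big).
\end{equation}
\end{lemma}

\prf Write $\sigma=\sigma(L_1,F)$ and fix $j<l$. The Jacobian of a projective map has mean one. Averaging over the lines, and then over the hyperplanes, of $F_l/F_{j-1}$ gives
\[
\E\exp\Big(-2\sum_{j<m\le l}(\sigma_j-\sigma_m)\Big)=1=\E\exp\Big(-2\sum_{j\le m<l}(\sigma_m-\sigma_l)\Big).
\]
By the Schwarz inequality, $\E e^{-(l-j+1)(\sigma_j-\sigma_l)}\le1$. The function $\sigma_j-\sigma_l$ does not vanish identically, as is seen on flags spanned by eigenvectors of $S_1$. Jensen's inequality now gives $\E e^{-(\sigma_j-\sigma_l)}<1$ and $\beta_j>\beta_l$.

In unitary frames adapted to the flags $L_n\cdots L_1[F]$, the $L_n$ become independent, identically distributed triangular matrices. Their differentials on the flag manifold are bounded and triangular, with diagonal entries of modulus $e^{-(\sigma_j-\sigma_l)}$. The matrix formed by the expected moduli of the entries has spectral radius less than one. Therefore
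\begin{equation}\label{contr}
\E\|d(L_n\cdots L_1)_F\|\le C\rho^n,\qquad\rho<1,
\end{equation}
uniformly in $F$ and locally uniformly in $z$. Integration along paths of flags shows that $L_0\cdots L_{-n}[F]$ converges to a limit that does not depend on $F$. The limit is a uniform invariant flag, and along it the cocycle is triangular with exponents $\beta_j$. By Oseledets' theorem ([17]) it is $F^+$.

The flag $L_0\cdots L_{-n}[F]$ is holomorphic in $z$. Its derivative is a sum over $m\le n$ of bounded vectors transported by the differential of $L_0\cdots L_{-m+1}$. The $m$th term has mean norm at most $C\rho^m$ by (\ref{contr}), and it converges as $n\to\infty$. So the derivatives converge in $L^1$. The two relations in (b) hold for holomorphic families, the second being the derivative of $(I-P_1)L_1P_0=0$, and they pass to the limit. The same arguments apply to $L_n^{-1}$ and $F^-$. \qed

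Let $P,Q$ be independent uniform subspaces of dimensions $j$ and $N-j$, and let $s_1\le s_2\le\dots$ be the singular values of $(I-Q)|_P$. The first $\min(j,N-j)$ of the numbers $x_l=s_l^2$ have the Jacobi density, proportional to $\prod_{l<m}(x_l-x_m)^2\prod_l(1-x_l)^{|N-2j|}$, and the others equal one ([8], Chapter 3). An affine change of variables gives
\begin{equation}\label{jac}
\PP(s_1^2>\eps)=(1-\eps)^{j(N-j)}.
\end{equation}
The projector onto $P$ along $Q$ has norm $1/s_1$, so it has a moment of order $3/2$.

\begin{lemma}\label{burke}
Let $P=F_j^+(z)$, $b=\im z$ and $\tilde S=\cD_{z,P}S$.

(a) The row $\tilde S$ has law $\PP$, the subspace $P$ is independent of $(\tilde S_n)_{n\le0}$, and $P^\perp=F^-_{N-j}(z,\tilde S)$.

(b) $P+2ib\,\partial_zP$ is the projector onto $F_j^+(z,\tilde S)$ along $P^\perp$. Consequently $\E\|b\,\partial_zP\|^{3/2}\le C$, with $C$ depending only on $N$.
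\end{lemma}

\prf The subspace $P_{-n}$ is uniform and independent of the spins to its right. By Lemma \ref{exchange} the map
\[
(P_{-n},S_{-n+1},\dots,S_m)\mapsto(\tilde S_{-n+1},\dots,\tilde S_m,P_m)
\]
preserves the uniform measure, which proves the first two claims. By (\ref{block}), $\tilde L_n$ acts on $P_{n-1}^\perp$ as $L_n$ acts on $\C^N/P_{n-1}$, with exponents $\beta_{j+1},\dots,\beta_N$. This proves the third.

If $\psi_n\in P_n$ is a solution, then $(P_n+2ibX_n)\psi_n$ is a solution for $\tilde S$, by (\ref{block}) and (\ref{rec}). Since $X_n$ is stationary and integrable, $\|X_n\|=o(|n|)$. The new solution therefore belongs to $F_j^+(z,\tilde S)$. The moment bound follows from (a) and (\ref{jac}). \qed

\begin{definition}
$T_{\zeta,k}S$ is the Darboux transform of $S$ at $\zeta$ with carrier $F_k^-(\zeta,S)$.
\end{definition}

By Lemma \ref{burke}, $T=T_{\zeta,k}$ preserves $\PP$, and its inverse is the transform with carrier $P=F^+_{N-k}(\zeta)$. Iterating part (a), the carriers $P,P\circ T^{-1},\dots,P\circ T^{-m+1}$ are independent and uniform. They are functions of the left half of $S$, and they are independent of the left half of $T^{-m}S$.

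\section{The symmetries of the magnet and the main theorems}

\subsection{Words and their growth rates}

\begin{definition}
The elementary symmetries are the maps $T_{\zeta,k}$, with carrier $V=F_k^-(\zeta)$, and the shift $\theta$, with $(\zeta,k)=(\zeta_1,k_1)$ and carrier $V=S_1$. The gauge and the charges of an elementary symmetry are
\[
G(z)=\exp\Big(V^\circ\log\frac{z-\zeta}{z-\bar\zeta}\Big),\qquad \ell=\tr(bV^\circ)^2,\quad p=a\ell,\quad q=\tr(bV^\circ)^3,
\]
where $\zeta=a+ib$ and $|z|>|\zeta|$. A word is a product $\Phi=T_1^{n_1}\cdots T_r^{n_r}$ of integer powers of elementary symmetries. Its gauge is defined by the rule $G^{\Phi\Psi}=(G^\Phi\circ\Psi)G^\Psi$, and its charges are defined by additivity.
\end{definition}

From now on $|z|$ exceeds $|\zeta_1|$ and the moduli of all parameters of the word, and
\[
\lambda=-1/z=x+iy .
\]
The gauge is holomorphic at $z=\infty$, has determinant one, and is unitary for real $z$. It satisfies $(G\circ\theta)L_1=(L_1\circ\Phi)G$, so that $F^\pm(z,\Phi S)=G(z)[F^\pm(z,S)]$. Define the displacement $J$ and the growth vector $B_z$ by
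\[
G=I+2i\lambda J+O(\lambda^2),\qquad B_z=\sigma(G(z),F^+(z)).
\]
Both obey the rule $J^{\Phi\Psi}=J^\Phi\circ\Psi+J^\Psi$, and $J=bV^\circ$ for an elementary symmetry. The components $B_1,\dots,B_N$ of $B_z$ have sum zero. By the end of Section 2, the surface of the Introduction can be realized as
\begin{equation}\label{surface}
\gamma(n,m)=J^\Phi,\qquad\Phi=\theta^nT_{\zeta_2,k_2}^{-m}.
\end{equation}

Words commute with all Darboux transformations. For any subspace $\mu$, with $\mu'=G(z,S)[\mu]$,
\begin{equation}\label{cov}
\Phi\cD_{z,\mu}S=\cD_{z,\mu'}\Phi S,\qquad G(\cdot,\cD_{z,\mu}S)=E_{z,\mu'}\,G(\cdot,S)\,E_{z,\mu}^{-1}.
\end{equation}
Indeed, for an elementary symmetry or its inverse, the carrier of $\cD_{z,\mu}S$ is the image of the carrier of $S$ under $E_{z,\mu}(\zeta)$. So the second identity is Lemma \ref{exchange}, and it implies the first. Both identities pass to products. They give
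\begin{equation}\label{addone}
J\circ\cD_{z,\mu}=J+(\im z)(\mu'-\mu),\qquad |B_{z'}\circ\cD_{z,\mu}-B_{z'}|\le C\log\Big|\frac{z'-\bar z}{z'-z}\Big| .
\end{equation}

For $0<\eps\le\frac12$ the size of a random variable will be measured by the norm
\[
\|Y\|_\eps=\sup\{\eps^{-1}\E[|Y|\phi]:\ 0\le\phi\le1,\ \E\phi\le\eps\}.
\]
It satisfies $\E|Y|\le\|Y\|_\eps\le\eps^{-1/s}\|Y\|_{L^s}$ for $s\ge1$, and $\PP(|Y|>\|Y\|_\eps)\le\eps$. Put $l_\eps=\log(2/\eps)$.

\begin{lemma}\label{mean}
There are vectors ${\bf u},{\bf v}\in\R^N$ with sum zero, where ${\bf u}_j=(N+1-2j)/(N^2-1)$ and ${\bf v}\ne0$ for $N\ge3$, with the following property. If the factors $T_i$ of $\Phi$ have parameters $z_i$, and $|z_i\lambda|\le\frac12$, then
\[
\E B_z=4\ell y^2{\bf u}-16p\,xy^2{\bf u}+8qy^3{\bf v}+O\Big(\sum|n_i|\,|z_i\lambda|^4\Big),
\]
\[
\|B_z-\E B_z\|_\eps\le C\sum\sqrt{l_\eps|n_i|}\;|z_i\lambda|,\qquad\|J\|_\eps\le C\sum\sqrt{l_\eps|n_i|}\;|z_i| .
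\]
\end{lemma}

\prf The successive carriers of a positive power of an elementary symmetry are independent, uniform, and independent of $F^+(z)$. So $B_z$ and $J$ are sums of independent terms for each power, and the inequalities follow from Hoeffding's inequality.

Up to a unitary factor, one step of the gauge is $e^{-\rho V^\circ}$, where
\[
\rho=\log\Big|\frac{z-\bar\zeta}{z-\zeta}\Big|=2by-4abxy+O(|\zeta\lambda|^3).
\]
For traceless Hermitian $H$ and uniform $F$, the function $\E\sigma(e^{-H},F)$ is analytic and invariant under conjugation. It therefore equals $(\tr H^2){\bf u}+(\tr H^3){\bf v}+O(|H|^4)$, and this gives the formula for $\E B_z$. The quadratic term of $\sigma_1+\dots+\sigma_j$ is $\tr(F_jH(I-F_j)H)$, whose mean is $j(N-j)\tr H^2/(N^2-1)$. This determines ${\bf u}$. Expanding $\sigma_1=\frac12\log(\psi^*e^{-2H}\psi)$, with $\psi$ a uniform unit vector, gives ${\bf v}_1=-2N/(3(N+1)(N+2))$ for $N\ge3$. \qed

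\subsection{Statement of the theorems}

\begin{definition}
Let $T_1,\dots,T_r$ be fixed. A sequence of words $\Phi_R=T_1^{n_1}\cdots T_r^{n_r}$, $R\to\infty$, has type $(\ell,p,q)$ if $\sum|n_i|=O(R^3)$ and
\[
R^{-2}\ell(\Phi_R)\to\ell,\qquad R^{-3}p(\Phi_R)\to p,\qquad R^{-3}q(\Phi_R)\to q .
\]
\end{definition}

For $N=2$ it is understood that $q=0$.

\begin{theorem}\label{exponent}
Let $\Phi_R$ have type $(\ell,p,q)$, and let $J$ be its displacement.

(a) $\PP(\|J\|>uR)\le Cu^{-9/4}$ for all $u>0$ and $R\ge1$.

(b) If $(p,q)\ne(0,0)$, then $\PP(\|J\|>cR)\ge c$ for all large $R$.
\end{theorem}

Let $W(\ell)$, $\ell\in\R$, be the conjugation invariant Brownian motion in the traceless Hermitian matrices with $W(0)=0$ and $\E\tr W(\ell)^2=|\ell|$.

\begin{theorem}\label{limit}
There are measurable functions $\cX(\ell,p,q)$ of $W$, depending only on $N$, with the following properties.

(a) For any finitely many sequences of words that have types, the variables $R^{-1}J^{\Phi_R}$ converge jointly in law to the corresponding variables $\cX(\ell,p,q)$.

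(b) $\cX(\ell,0,0)=W(\ell)$, and each process $\cX(\cdot,p,q)$ has the increments of a Brownian motion with the law of $W$. For $h>0$ the fields $\cX(h^2\ell,h^3p,h^3q)$ and $h\cX(\ell,p,q)$ have the same law.

(c) If $(p,q)\ne(p',q')$, then $\cX(0,p,q)\ne\cX(0,p',q')$ with positive probability.
\end{theorem}

\begin{corollary}\label{cor}
Consider the magnet (\ref{rule}) in equilibrium, with $p,q$ given by (\ref{pq}). Let $v(\ell)=\E\tr\cX(\ell,p,q)^2$.

(a) The convergence (\ref{intro}) holds. The laws of the fields $\cX(\ell,tp,tq)$, $\ell\in\R$, $t\ge0$, are different for different pairs $(p,q)$.

(b) If $n\ell_1=t+O(1)$ and $m\ell_2=t+O(1)$, then $t^{-2/3}\E\tr\gamma(n,m)^2\to v(0)$. The number $v(0)$ is finite, and it is positive if and only if $(p,q)\ne(0,0)$.

(c) Let $s(n,m)=\gamma(n,m)-\gamma(n-1,m)$ and $t=m\ell_2$. For $\varphi\in C_c^\infty(\R)$,
\[
\sum_n\E\tr\big(s(n,m)s(1,0)\big)\,\varphi\Big(\frac{n\ell_1-t}{t^{2/3}}\Big)\longrightarrow\frac{\ell_1}2\int v\varphi''\,d\ell\qquad(m\to\infty).
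\]
If $(p,q)\ne(0,0)$, the distribution $v''$ is not supported at the origin.
\end{corollary}

For $N\ge3$ every pair $(p,q)\neq(0,0)$ is attained, already with $k_1=k_2=1$.

\section{The flux of solitons}

\subsection{The flux formula}

Fix $0<j<N$, and write $b=\im z$ and
\[
P=F_j^+(z),\qquad Q=F^-_{N-j}(z),\qquad X^+=\partial_zP,\qquad X^-=\partial_zQ .
\]
Let $\Pi_j$ be the projector onto $P$ along $Q$, and let $\kappa_j=-\tr(\Pi_jX^+)$. Let $\Xi$ be a matrix whose columns are unit vectors spanning the lines $F_l^+\cap F^-_{N+1-l}$. The error terms will be bounded by
\[
K_z=K^0+K^0\circ\Phi,\qquad K^0=1+\log(N\|\Xi^{-1}\|)+b\sum_j|\kappa_j| .
\]
The flag $F^-$ is uniform and independent of $(F^+,X^+)$. So (\ref{jac}) and Lemma \ref{burke} give
\begin{equation}\label{K}
\E K_z^{3/2}\le C,
\end{equation}
where $C$ depends only on $N$. The matrix $(\Xi\circ\Phi)^{-1}G\,\Xi$ is diagonal, and the logarithms of the moduli of its entries are $B_l+O(K_z)$. In particular
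\begin{equation}\label{normG}
\log\|G(z)\|\le C(|B_z|+K_z).
\end{equation}

Let $\mu^-=F^-_{N-j-1}$ and $\mu^+=F^-_{N-j+1}$. The subspaces $\mu$ of dimension $N-j$ between them form a projective line $\cL_j(z,S)$, which is identified with the set of lines in the plane $\mu^+\ominus\mu^-$. It has two marked points,
\[
m^-=F^-_{N-j},\qquad m^+=\mu^-+(F_j^+\cap\mu^+).
\]
Given $F^-$, the point $m^+$ is uniform on $\cL_j$. Let $v^\pm$ be unit vectors of the plane that span $m^\pm$. If $\mu$ is spanned by $\psi=wv^++v^-$, put
\[
\chi(\mu)=\frac{\psi^*(wv^+)}{|\psi|^2},\qquad d^\times w=\frac{d^2w}{\pi|w|^2}.
\]
The matrix $G(z)$ maps $\cL_j(z,S)$ onto $\cL_j(z,\Phi S)$ and respects the marked points. Denoting images by a prime, $|w'|=e^{g}|w|$ with $g=B_j-B_{j+1}+O(K_z)$.

\begin{definition}
The crossing measure is the complex measure $\omega_j=(\chi(\mu')-\chi(\mu))\,d^\times w$ on $\cL_j(z,S)$.
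\end{definition}

With $s=(v^+)^*v^-$ one has $|\chi|=|w||w+s|/(|w+s|^2+1-|s|^2)$. So the integral of $|\chi|\,d^\times w$ over $|w|<1$ is bounded uniformly in $s$. The same holds for $1-\chi$ over $|w|>1$. Hence
\begin{equation}\label{annulus}
\omega_j=(1_{|w'|>1}-1_{|w|>1})\,d^\times w+(\text{a measure of total variation}\le C).
\end{equation}
The first term is carried by an annulus and has mass $2g$. One may think of $\cD_{z,\mu}$ as inserting a soliton with eigenvalue $z$ at the position $\log|w|$. The annulus then consists of the solitons that $\Phi$ carries across the origin.

Let $\Delta=b^2(\partial_a^2+\partial_b^2)$ and $d{\rm vol}=b^{-2}d^2z$ be the Laplacian and the area of the hyperbolic plane $z=a+ib$. They have the same form in the coordinate $\lambda$. Put $B_{(j)}=B_1+\dots+B_j$.

\begin{theorem}\label{flux}
For every word, every bounded Borel function $Z$ of the row, and every smooth function $\varphi(z)$ with compact support,
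\[
\begin{aligned}
\int\Delta\varphi\;\E[ZB_{(j)}]\vol={}&\frac{j(N-j)}2\int\varphi\;\E\int_{\cL_j}Z(\cD_{z,\mu}S)\,\omega_j(d\mu)\vol\\
&-2\int\partial_{\bar z}\varphi\;\E[Z(\kappa_j\circ\Phi-\kappa_j)]\,d^2z .
\end{aligned}
\]
\end{theorem}

The proof uses two lemmas on rows conditioned to have an eigenvalue at $z$.

\subsection{Rows with a prescribed eigenvalue}

Write $(I-Q)e_l=s_lf_l$ for the singular value decomposition of $(I-Q)|_P$, so that $\Pi_j=\sum s_l^{-1}e_lf_l^*$. Put $s=s_1$, $e=e_1$ and $f=f_1$. The Jacobi density shows that, as $\eps\to0$, the law of $(P,Q)$ conditioned on $s^2\le\eps$ converges to a $U_N$-invariant law $\varpi$. Under $\varpi$ one has $s=0<s_2$, the vector $e$ spans $P\cap Q$, and $f$ spans $(P+Q)^\perp$.

Define a law $\PP_z$ on rows as follows. Choose $(P,Q)$ according to $\varpi$. Then choose the two halves of the row independently, according to $\PP$ conditioned on $F_j^+(z)=P$ and on $F^-_{N-j}(z)=Q$. The conditional laws for different values of $P$, or of $Q$, are conjugate under $U_N$, so they are defined for every value. Under $\PP_z$ each half separately has its usual law.

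\begin{lemma}\label{pole}
For bounded Borel $Z$, in the sense of distributions,
\[
\partial_{\bar z}\,\E[Z\Pi_j]=j(N-j)\,\E_z\big[Z\;\overline{f^*(X^+-X^-)e}\;ef^*\big].
\]
\end{lemma}

\prf After testing against $\varphi(z)$, both sides are finite measures in the row. So it is enough to treat a continuous function $Z$ of finitely many spins.

Let $\eta$ be smooth and increasing, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. The matrix $\Pi^\eps=\eta(s^2/\eps)\Pi_j$ is a Lipschitz function of $(P,Q)$, smooth outside a null set, and it tends to $\Pi_j$ in $L^1$. The number $s^2$ is an eigenvalue of $P(I-Q)P$ with eigenvector $e$. Since $\partial_{\bar z}P=(X^+)^*$ and $\partial_{\bar z}Q=(X^-)^*$, Lemma \ref{weyl}(b) gives
\[
\partial_{\bar z}s^2=s\,\overline{f^*(X^+-X^-)e}.
\]
The matrix $\Pi_j$ is holomorphic in $(P,Q)$ where $s>0$. So the chain rule for Sobolev functions yields
\[
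\partial_{\bar z}\Pi^\eps=\eps^{-1}\eta'(s^2/\eps)\;\overline{f^*(X^+-X^-)e}\;\Big(ef^*+\sum_{l\ge2}\frac s{s_l}e_lf_l^*\Big).
\]
By conjugation invariance, $\E[ZX^\pm\mid P,Q]$ is a continuous function of $(P,Q)$, bounded locally uniformly in $z$. By (\ref{jac}) the law of $(P,Q)$ weighted by $\eps^{-1}\eta'(s^2/\eps)$ converges to $j(N-j)\varpi$, and the sum over $l\ge2$ disappears in the limit. \qed

\begin{lemma}\label{palm}
Under $\PP_z$ the row $\tilde S=\cD_{z,P}S$ has law $\PP$, and, given $\tilde S$, the subspace $\mu=P^\perp$ is uniform on $\cL_j(z,\tilde S)$. The vectors $f$ and $e$ span $\mu\ominus\mu^-$ and $\mu^+\ominus\mu$. The marked points $m^\pm$ of $\cL_j(z,\tilde S)$ are spanned by $\xi^\pm f+e$, where
\[
\xi^\pm=2ib\,f^*X^\pm e .
\]
\end{lemma}

\prf Define for the moment $\mu^-=\mu\ominus\C f$ and $\mu^+=\mu\oplus\C e$. Let $G$ and $\tilde G$ be related as in (\ref{block}), with $\zeta=z$. Define unit vectors $e',f'$ by $Ge=\alpha_2e'$ and $f'^*G=\alpha_1f^*$. By (\ref{block}), $\tilde G$ carries $(\mu^-,\mu,\mu^+)$ to the flag defined in the same way by $(e',P',f')$. In the bases $(f,e)$ and $(f',e')$ it acts on $\mu^+/\mu^-$ by
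\begin{equation}\label{tri}
\begin{pmatrix}\alpha_1&\alpha_0\\0&\alpha_2\end{pmatrix},\qquad\alpha_0=2ib\,f'^*(\partial_zG)e .
\end{equation}
In particular the Jacobian of $\mu\mapsto\mu'$ on the projective line is $|\alpha_2/\alpha_1|^2$.

Apply this to $G=L_n\cdots L_1$, and replace $Q$ by $Q_0=G^{-1}[Q_n]$, where $Q_n$ is uniform and independent of everything else. By Lemma \ref{weyl} and conjugation invariance, the resulting conditioned laws converge weakly to $\PP_z$ as $n\to\infty$. For fixed $n$ the law of the right half is the limit, as $\eps\to0$, of
\[
\frac{1_{s(P_0,Q_0)^2\le\eps}}{j(N-j)\eps}\,dS_1\cdots dS_n\,dP_0\,dQ_n
=\frac{1_{s(P_0,Q_0)^2\le\eps}}{j(N-j)\eps}\,d\tilde S_1\cdots d\tilde S_n\,dP_n\,dQ_n .
\]
The equality is Lemma \ref{exchange}. The projectors at the two ends are conjugate by $G$. Hence the ratio $s(P_0,Q_0)/s(P_n,Q_n)$ is bounded above and below, and comparison of the singular terms shows that it tends to $|\alpha_2/\alpha_1|$. The limit law is thus
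\[
|\alpha_2/\alpha_1|^{-2}\,d\tilde S_1\cdots d\tilde S_n\;\varpi(dP_n,dQ_n).
\]
Under $\varpi$ the flag $(\mu_n^-,\mu_n,\mu_n^+)$ is uniform, and the weight is the inverse of the Jacobian found above. So the spins $\tilde S_1,\dots,\tilde S_n$ and the pair $(\mu_n^-,\mu_n^+)$ are independent and uniform, and $\mu_0$ is uniform on the line between $\mu_0^-$ and $\mu_0^+$. By Lemma \ref{weyl}, the pair $(\mu_0^-,\mu_0^+)$ converges to $(F^-_{N-j-1},F^-_{N-j+1})$ of $\tilde S$. By Lemma \ref{burke}, the left half of $\tilde S$ has its usual law and is independent of all of this. The first two claims follow.

Equation (\ref{rec}), for $P$ or for $Q$, gives $\alpha_2\xi_1^\pm=\alpha_1\xi_0^\pm+\alpha_0$ for one step of the row. So the lines spanned by $\xi_n^\pm f_n+e_n$ are invariant under (\ref{tri}). The exponents of this two dimensional cocycle are $\beta_j>\beta_{j+1}$. Hence any two invariant lines other than $m^+$ approach each other exponentially as $n\to-\infty$. The invariant line spanned by $f_n$ is almost surely not $m^+$. Also $\xi_n^+=o(|n|)$ as $n\to-\infty$, because the left half has its usual law. So $\xi^+f+e$ spans $m^+$. The same argument for $n\to+\infty$ shows that $\xi^-f+e$ spans $m^-$. \qed

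\noindent{\bf Proof of Theorem \ref{flux}.}\quad Let $A=G^{-1}\partial_zG$. Then, almost everywhere,
\begin{equation}\label{first}
2\partial_zB_{(j)}=\tr(A\Pi_j)+\kappa_j\circ\Phi-\kappa_j .
\end{equation}
This identity involves only $P$ and its first derivative at one point, so it may be checked when $P$ is spanned by the columns of a holomorphic matrix $\psi(z)$. With $\psi^\dagger=(\psi^*\psi)^{-1}\psi^*$,
\[
\partial_z\log\det(\psi^*\psi)=\tr(\psi^\dagger\partial_z\psi)=\tr(\psi^\dagger\Pi_j\partial_z\psi)+\kappa_j .
\]
The same formula for $G\psi$, whose projector is $G\Pi_jG^{-1}$, has right side $\tr(\psi^\dagger\Pi_j(A\psi+\partial_z\psi))+\kappa_j\circ\Phi$. Subtraction gives (\ref{first}).

Expand $A$ in powers of $1/z$. The coefficients are bounded functions of the row, so Lemma \ref{pole} gives
\begin{equation}\label{second}
\partial_{\bar z}\,\E[Z\tr(A\Pi_j)]=j(N-j)\,\E_z\big[Z\;\overline{f^*(X^+-X^-)e}\;f^*Ae\big].
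\end{equation}
By Lemma \ref{palm}, $S=\cD_{z,\mu}\tilde S$. By (\ref{cov}), the gauges of the word at $S$ and at $\tilde S$ are related as in (\ref{block}). So (\ref{tri}) applies, and $f^*Ae=\alpha_0/(2ib\alpha_1)$.

The coordinates of the marked points transform by $\alpha_2\xi'^\pm=\alpha_1\xi^\pm+\alpha_0$. Moreover $\chi=\xi^+/(\xi^+-\xi^-)$. Therefore $\alpha_0/\alpha_1=(\xi^+-\xi^-)(\chi(\mu')-\chi(\mu))$, and
\[
\overline{f^*(X^+-X^-)e}\;f^*Ae=\frac{|\xi^+-\xi^-|^2}{4b^2}\,\big(\chi(\mu')-\chi(\mu)\big).
\]
Let $D=|v^+\wedge v^-|$ and $\psi=wv^++v^-$. The uniform measure on $\cL_j$ is $D^2d^2w/(\pi|\psi|^4)$, and $|\xi^+-\xi^-|=|\psi|^2/(D|w|)$. So $|\xi^+-\xi^-|^2d\mu=d^\times w$, and the right side of (\ref{second}) equals
\[
\frac{j(N-j)}{4b^2}\,\E\int Z(\cD_{z,\mu}S)\,\omega_j(d\mu).
\]
Since $\Delta=4b^2\partial_{\bar z}\partial_z$, the theorem follows from (\ref{first}). \qed

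\section{The dynamical exponent}

\subsection{A maximum principle for the fluctuations}

If $Z(\cD_{z,\mu}S)$ is replaced by $Z(S)$ and the terms of size $K_z$ are dropped, then Theorem \ref{flux} and (\ref{annulus}) become the linearized Toda system
\[
\Delta B_{(j)}=j(N-j)\,(2B_{(j)}-B_{(j-1)}-B_{(j+1)}),\qquad B_{(0)}=B_{(N)}=0 .
\]
The operator on the right preserves the polynomials in $j$ of degree $\le\nu+1$ that vanish at $0$ and $N$, and it multiplies the leading coefficient by $\nu(\nu+1)$. So its eigenvalues are $\nu(\nu+1)$, $1\le\nu<N$. Let $B^\nu$ be the coordinates of $B$ in a basis of eigenvectors. The exact statement is then
\begin{equation}\label{toda}
\begin{aligned}
\Big|\int\big(\Delta\varphi-\nu(\nu+1)\varphi\big)\E[ZB^\nu]\vol\Big|\le{}&C\int(|\varphi|+|\nabla\varphi|)\,\E[|Z|K_z]\vol\\
&+C\sum_j\int|\varphi|\;\E\int|Z\circ\cD_{z,\mu}-Z|\,d|\omega_j|\vol,
\end{aligned}
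\end{equation}
where the gradient is hyperbolic and $|\omega_j|(\cL_j)\le C(|B_z|+K_z)$.

\begin{theorem}\label{max}
Suppose that $\zeta_1$ and all parameters of a word have modulus at most $1/(2r)$. Let
\[
\Theta(\lambda)=\eps^{-2/3}+D|\lambda|^\tau,\qquad D\ge0,\quad\tau\in\{\tfrac32,\tfrac74\}.
\]
Assume that $l_\eps|\E B|\le C_0\Theta^2$ for $|\lambda|\le r$, and that $\|B-\E B\|_\eps\le C_0\Theta$ for $r/e\le|\lambda|\le r$. Then $\|B-\E B\|_\eps\le C\Theta$ for all $|\lambda|\le r$, where $C$ depends only on $N$ and $C_0$.
\end{theorem}

\prf Fix $|\lambda_0|<r/e$, and let $\mathcal B$ be the hyperbolic disc of radius one about $\lambda_0$. On $\mathcal B$ the numbers $|\lambda|$ and $y$ differ from their values at $\lambda_0$ by at most a factor $e$. Denote the average over $\partial\mathcal B$ by ${\rm av}$.

Let $\varphi_\nu\ge0$ be the Dirichlet Green function of $\nu(\nu+1)-\Delta$ in $\mathcal B$ with pole $\lambda_0$, extended by zero. Then
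\[
(\nu(\nu+1)-\Delta)\varphi_\nu=\delta_{\lambda_0}-\vartheta_\nu\,{\rm av},\qquad0<\vartheta_\nu\le\vartheta_1=1/\cosh1 .
\]
The function $\E[ZB_z]$ is continuous by Lemma \ref{weyl}. So (\ref{toda}) extends to $\varphi_\nu$ by mollification, and its left side becomes $|\E[ZY]|$, where
\[
Y=B^\nu_{\lambda_0}-\vartheta_\nu\,{\rm av}\,B^\nu .
\]
By (\ref{addone}), $|Y\circ\cD_{z,\mu}-Y|\le\delta(z)$, where $\delta$ is bounded on $\mathcal B$ apart from a logarithmic singularity at the centre. Hence $\int\varphi_\nu\,\delta e^{\delta/\rho}\vol\le C$ for all $\rho\ge\rho_0(N)$.

For such $\rho$ put $\phi(u)=\min(1,e^{(|u|-u_0)/\rho})$, with $u_0>0$ chosen so that $\E\phi(Y)=\eps$. Take $Z=\phi_1(Y)$, where $\phi_1(u)=\phi(u)\max(-1,\min(1,u/\rho))$. Then
\[
|Z\circ\cD_{z,\mu}-Z|\le2\rho^{-1}\delta\,e^{\delta/\rho}\phi(Y).
\]
By (\ref{K}), $\|K_z\|_\eps\le C\eps^{-2/3}$. So (\ref{toda}) and the definition of the norm give
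\[
\eps^{-1}\E[|Y|\phi(Y)]\le\rho+\eps^{-1}\E[ZY]\le\rho+C\eps^{-2/3}+C\rho^{-1}\sup_{\mathcal B}\|B\|_\eps .
\]
Call the left side $I$. Since $\phi(Y)=1$ when $|Y|\ge u_0$, one has $\|Y\|_\eps\le u_0+I$. Since $\phi(Y)\le\eps/2$ when $|Y|\le u_0-\rho l_\eps$, one has $u_0\le\rho l_\eps+2I$. Thus
\begin{equation}\label{stein}
\|Y\|_\eps\le C\Big(\rho l_\eps+\eps^{-2/3}+\rho^{-1}\sup_{\mathcal B}\|B\|_\eps\Big).
\end{equation}

Let $\tilde\Theta=\eps^{-2/3}+D(|\lambda|^\tau+8y^\tau)$, which lies between $\Theta$ and $9\Theta$. Because $y^2|\lambda|^{\tau-2}\le y^\tau$,
\[
\Delta\tilde\Theta\le D\big(\tau^2+8\tau(\tau-1)\big)y^\tau\le\tfrac74\tilde\Theta .
\]
Integration against $\varphi_1$ gives $\vartheta_1\,{\rm av}\,\tilde\Theta\le(1-\eta)\tilde\Theta(\lambda_0)$ with an absolute constant $\eta>0$.

Let $\mathcal M$ be the supremum of $\|B^\nu-\E B^\nu\|_\eps/\tilde\Theta$ over $\nu$ and $|\lambda|\le r$. It is finite, since $G^{\pm1}$ is bounded. In (\ref{stein}) take $\rho=h\Theta(\lambda_0)/l_\eps$, with $h$ a large constant. This is admissible because $l_\eps\le C\eps^{-2/3}$. The hypothesis on $\E B$ then gives
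\[
\|Y-\E Y\|_\eps\le C(h+\mathcal M/h)\,\tilde\Theta(\lambda_0).
\]
Fix $h$ so that $C/h\le\eta/2$. By the definition of $Y$,
\[
\|B^\nu_{\lambda_0}-\E B^\nu_{\lambda_0}\|_\eps\le\big((1-\eta/2)\mathcal M+C\big)\tilde\Theta(\lambda_0).
\]
Together with the hypothesis for $r/e\le|\lambda|\le r$, this implies $\mathcal M\le C$. \qed

\subsection{The upper bound}

The function $\log\|G\|$ is subharmonic in $\lambda$ and vanishes on the real axis. At $\lambda=iy$ it is at least $2y\|J\|/(N-1)-O(y^2)$, because $J$ is Hermitian and traceless. Compare it with its Poisson integral in a half disc of radius $\rho\le r$. By (\ref{normG}) and (\ref{K}), this gives
\begin{equation}\label{JB}
\|J\|_\eps\le\frac C\rho\Big(\eps^{-2/3}+\sup_{|\lambda|=\rho}\|B\|_\eps\Big).
\end{equation}

\noindent{\bf Proof of Theorem \ref{exponent}(a).}\quad Fix $r$ as in Theorem \ref{max}. By Lemma \ref{mean}, for $|\lambda|\le r$,
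\[
|\E B|\le C(1+|R\lambda|^3),\qquad\|B-\E B\|_\eps\le C\sqrt{l_\eps R^3}.
\]
Theorem \ref{max} applies with $\tau=\frac32$ and $D=\sqrt{l_\eps R^3}$, and it gives
\begin{equation}\label{sharp}
\|B-\E B\|_\eps\le C\Big(\eps^{-2/3}+\sqrt{l_\eps|R\lambda|^3}\Big).
\end{equation}
So $\|J\|_\eps\le C\rho^{-1}(\eps^{-2/3}+(R\rho)^3)$ by (\ref{JB}). If $\rho=\eps^{-2/9}/R$ is at most $r$, this choice gives $\|J\|_\eps\le CR\eps^{-4/9}$. Otherwise $R\le C\eps^{-2/9}$, and the same bound follows from the estimate $\|J\|_\eps\le C\sqrt{l_\eps R^3}$ of Lemma \ref{mean}. Hence $\PP(\|J\|>CR\eps^{-4/9})\le\eps$ for every $\eps\le\frac12$. \qed

\subsection{The lower bound}

\noindent{\bf Proof of Theorem \ref{exponent}(b).}\quad The vector $-16p\,xy^2{\bf u}+8qy^3{\bf v}$ has sum zero, and it is not zero at some point $\lambda_*$. Replacing $\Phi_R$ by its inverse changes the sign of this vector and preserves the law of $\|J\|$. So it may be assumed that its $j$th component exceeds the next one at $\lambda_*$, for some $j$.

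Let $\varphi_*\ge0$ be a nonzero smooth function supported near $\lambda_*$. For a large number $M$ put $\rho=M^{1/3}/R$ and $\varphi(\lambda)=\varphi_*(\lambda/\rho)$. In what follows the constants do not depend on $M$, and $R$ is large in terms of $M$. On the support of $\varphi$, Lemma \ref{mean} and (\ref{sharp}) give
\begin{equation}\label{gap}
cM\le\E g\le CM,\qquad\E|B-\E B|+\E|g-\E g|\le C\sqrt M,\qquad c\le b\rho\le C.
\end{equation}
Theorem \ref{flux} with $Z=1$ shows that $\int\Delta\varphi\;\E B_{(j)}\vol\ge cM$.

Now let $Z$ be the indicator of the event $\|J\|\le\eta/\rho$, with $\eta$ small, and let $\pi_0=\E Z$. By (\ref{gap}), the left side in Theorem \ref{flux} is at least $cM\pi_0-C\sqrt M$.

To bound the right side, consider a point $\mu$ with $|w|<\eta$ and $|w'|>1/\eta$. Then $\|\mu-m^-\|\le2\eta$ and $\|\mu'-m'^+\|\le2\eta$. The transformation $\cD_{z,m^-}$ is $T=T_{z,N-j}$. So (\ref{addone}) gives
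\[
J\circ\cD_{z,\mu}-J\circ T=b\,(m'^+-m'^-)+O(b\eta).
\]
Thus $Z\circ\cD_{z,\mu}=1$ implies that $Z\circ T=0$ or $\|m'^+-m'^-\|\le C\eta$. This event does not depend on $\mu$. Its probability is at most $1-\pi_0+C\eta^2$, because $T$ preserves $\PP$ and $m'^+$ is uniform given $m'^-$.

If $g>0$, the rest of the annulus in (\ref{annulus}) has measure at most $4\log(1/\eta)$. The case $g<0$ contributes at most $C\sqrt M$, by (\ref{gap}). Therefore
\[
cM\pi_0\le CM(1-\pi_0+\eta^2)+C\sqrt M+C\log(1/\eta).
\]
Choosing first $\eta$ small and then $M$ large gives $1-\pi_0\ge c'>0$. \qed

\section{The scaling limit}

\subsection{Darboux transformations of Brownian motion}

A row defines a polygon with increments $\gamma_n-\gamma_{n-1}=b_1S_n^\circ$. A word acts on polygons by $(\Phi\gamma)_n=\gamma_n+J\circ\theta^n$. Let $\gamma^R$ be the piecewise linear path that takes the value $\gamma_n/R$ at $\ell=n\ell_1/R^2$. If $\gamma_0=0$, then $\gamma^R$ converges in law to $W$ by Donsker's theorem.

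\begin{lemma}\label{brown}
For each $(\zeta,k)$ there are measurable maps $\cT_{\zeta,k}^{\pm1}$ of paths, commuting with translations of the matrices and depending only on $\zeta,k,N$, such that
\[
\big(\gamma^R,(T_{R\zeta,k}^{\pm1}\gamma)^R\big)\longrightarrow\big(W,\cT_{\zeta,k}^{\pm1}W\big)
\]
in law, for the topology of locally uniform convergence. Any finite family of compositions of these transformations converges jointly as well.
\end{lemma}

\prf Up to a scalar factor,
\[
L_n(R\zeta)=\exp\big(-2ib_1(R\zeta)^{-1}(1+O(R^{-1}))S_n^\circ\big),
\]
where the factor $1+O(R^{-1})$ is deterministic. The matrices $S_n^\circ$ are bounded, centred and independent. By the diffusion approximation for Markov chains ([7], Chapter 7), the products of the $L_n$ converge, jointly with $\gamma^R$, to the flow $\mathcal G(\ell,\ell')$ of the Stratonovich equation $d\mathcal G=-2i\zeta^{-1}(\circ\,dW)\,\mathcal G$. By Lemma \ref{mean} its Lyapunov exponents are the components of $4(\im\zeta^{-1})^2{\bf u}$, which are distinct.

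The carriers of $T_{R\zeta,k}$ along the row are therefore tight. In any limit they form a process with $V(\ell)=\mathcal G(\ell,\ell')[V(\ell')]$, where $V(\ell')$ is uniform and independent of the increments of $W$ to the left of $\ell'$. Let $\ell'\to+\infty$. By Oseledets' theorem, $V(\ell)$ is the subspace associated with the $k$ smallest exponents. It is thus a function of the increments of $W$, and $\cT_{\zeta,k}W=W+(\im\zeta)V^\circ$. The inverse is treated in the same way, with $\ell'\to-\infty$.

In a composition, every intermediate polygon has increments with law $\PP$. The rescaled polygons are jointly tight, and in any limit each consecutive pair lies on the graph of the corresponding map $\cT^{\pm1}$. This determines the limit. \qed

\subsection{Construction of the limit}

\noindent{\bf Proof of Theorem \ref{limit}.}\quad Let $d_2$ and $d_3$ be the traces of the square and the cube of $P^\circ$, for a line $P$. Given $(\ell,p,q)$ and a small $\delta>0$, put
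\[
n=\lfloor\ell R^2/\ell_1\rfloor,\qquad n_1=\lfloor p/(2d_2\delta^3)\rfloor,\qquad n_2=\lfloor q/(2d_3\delta^3)\rfloor,
\]
with $n_2=0$ if $N=2$. Consider the word
\[
\Psi=\theta^n\;T_{R\delta(1+i),1}^{n_1}\;T_{R\delta(-1+i),1}^{-n_1}\;T_{R\delta i,1}^{n_2}\;T_{R\delta i,N-1}^{-n_2}.
\]
Its charges are $R^2(\ell+o(1))$, $R^3(p+O(\delta^3)+o(1))$ and $R^3(q+O(\delta^3)+o(1))$. The same formula, with $R\delta$ equal to a generic constant, shows that sequences of every type exist.

For fixed $\delta$, Lemma \ref{brown} shows that $R^{-1}J^\Psi$ converges to a function $\cX_\delta(\ell,p,q)$ of $W$ that depends only on $N$. The convergence is joint for finitely many choices of $(\delta,\ell,p,q)$.

Let $\Phi_R$ be any sequence of type $(\ell,p,q)$. The claim is that
\begin{equation}\label{approx}
\limsup_{R\to\infty}R^{-1}\E\|J^\Psi-J^{\Phi_R}\|\le C\delta^{1/7}.
\end{equation}
Apply Theorem \ref{max} to the word $\Psi\Phi_R^{-1}$, with $\eps=\frac12$ and $r=1/(4\delta R)$. Its growth vector is $B=(B^\Psi-B^{\Phi_R})\circ\Phi_R^{-1}$. For large $R$ and $|\lambda|\le r$, the charges cancel in Lemma \ref{mean} and leave
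\[
|\E B|\le C(1+\delta|R\lambda|^4).
\]
Lemma \ref{mean} for $\Psi$ and (\ref{sharp}) for $\Phi_R$ give $\E|B-\E B|\le C\delta^{-3/2}$ in the same range. So the hypotheses hold with
\[
\Theta=2^{2/3}+\delta^{1/4}|R\lambda|^{7/4}
\]
and with a constant $C_0$ independent of $\delta$. It follows that $\E|B|\le C$ on the half circle $|R\lambda|=\delta^{-1/7}$. Now (\ref{JB}) proves (\ref{approx}), because
\begin{equation}\label{diff}
J^{\Psi\Phi^{-1}}\circ\Phi=J^\Psi-J^\Phi .
\end{equation}

By (\ref{approx}) and Fatou's lemma, $\E\|\cX_\delta-\cX_{\delta'}\|\le C(\delta^{1/7}+\delta'^{1/7})$. Define $\cX$ as the limit of $\cX_\delta$ in $L^1$. Then (\ref{approx}) gives (a).

The first two claims of (b) hold for each $\cX_\delta$. The scaling law follows from (a) on replacing $R$ by $hR$.

For (c), take sequences $\Phi_R$ and $\Phi_R'$ of types $(0,p,q)$ and $(0,p',q')$. Apply Theorem \ref{exponent}(b) to $\Phi_R'\Phi_R^{-1}$, and use (\ref{diff}) and (a). \qed

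\noindent{\bf Proof of Corollary \ref{cor}.}\quad With $n,m$ as in (\ref{intro}), the words (\ref{surface}) have type $(\ell,tp,tq)$. This proves the convergence. Each limit field is a function of its slice $t=0$. So two such fields with the same law coincide almost surely, and Theorem \ref{limit}(c) completes the proof of (a).

By Theorem \ref{exponent}(a) the variables $R^{-2}\tr J^2$ are uniformly integrable. This gives (b), with the help of Theorem \ref{limit}(b) and (c).

For (c), let $U(n)=\E\tr\gamma(n,m)^2$. By shift invariance,
\[
2\,\E\tr\big(s(n,m)s(1,0)\big)=U(n)-2U(n-1)+U(n-2).
\]
Since $t^{-2/3}U(n)\to v(\ell)$ whenever $(n\ell_1-t)/t^{2/3}\to\ell$, summation by parts gives the stated limit.

The function $v$ is continuous and $v(\ell)/|\ell|\to1$ at infinity, because $\cX(\cdot,p,q)$ has Brownian increments. If $v''$ is supported at the origin, then $v(\ell)=v(0)+|\ell|$. In that case
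\[
\E\tr\big((\cX(\ell,p,q)-\cX(0,p,q))W(\ell)\big)=\tfrac12\big(v(\ell)+v(-\ell)-2v(0)\big)=|\ell|,
\]
so that $\cX(\ell,p,q)-W(\ell)=\cX(0,p,q)$ for every $\ell$. By construction the left side is the function $\cX(0,p,q)$ evaluated on the increments of $W$ shifted by $\ell$. By ergodicity this function is constant, and by conjugation invariance it is zero. Theorem \ref{limit}(c) then gives $p=q=0$. \qed

\begin{center}\textbf{References}\end{center}

[1]. Aggarwal A., and Nicoletti M., Fluctuations for the Toda lattice, arXiv:2604.14346 (2026)

[2]. Bal\'azs M., and Sepp\"al\"ainen T., Order of current variance and diffusivity in the asymmetric simple exclusion process, Ann. Math. (171), (2010), p 1237-1265

[3]. Chatterjee S., Stein's method for concentration inequalities, Probab. Theory Related Fields (138), (2007), p 305-321

[4]. Croydon D.A., and Sasada M., Detailed balance and invariant measures for discrete KdV- and Toda-type systems, arXiv:2007.06203 (2020)

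[5]. Das A., Kulkarni M., Spohn H., and Dhar A., Kardar-Parisi-Zhang scaling for an integrable lattice Landau-Lifshitz spin chain, Phys. Rev. E (100), (2019), 042116

[6]. De Nardis J., Gopalakrishnan S., Ilievski E., and Vasseur R., Superdiffusion from emergent classical solitons in quantum spin chains, Phys. Rev. Lett. (125), (2020), 070601

[7]. Ethier S.N., and Kurtz T.G., \textit{Markov Processes: Characterization and Convergence}, Wiley (1986), New York

[8]. Forrester P.J., \textit{Log-Gases and Random Matrices}, Princeton Univ. Press (2010), Princeton

[9]. Goncharenko V.M., and Veselov A.P., Yang-Baxter maps and matrix solitons, arXiv:math-ph/0303032 (2003)

[10]. Gopalakrishnan S., and Vasseur R., Kinetic theory of spin diffusion and superdiffusion in XXZ spin chains, Phys. Rev. Lett. (122), (2019), 127202

[11]. Ilievski E., De Nardis J., Medenjak M., and Prosen T., Superdiffusion in one-dimensional quantum lattice models, Phys. Rev. Lett. (121), (2018), 230602

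[12]. Ilievski E., De Nardis J., Gopalakrishnan S., Vasseur R., and Ware B., Superuniversality of superdiffusion, Phys. Rev. X (11), (2021), 031023

[13]. Jurdjevic V., The symplectic structure of curves in three dimensional spaces of constant curvature and the equations of mathematical physics, arXiv preprint (2007)

[14]. Krajnik \v Z., Ilievski E., and Prosen T., Integrable matrix models in discrete space-time, SciPost Phys. (9), (2020), 038

[15]. Krajnik \v Z., and Prosen T., Kardar-Parisi-Zhang physics in integrable rotationally symmetric dynamics on discrete space-time lattice, J. Stat. Phys. (179), (2020), p 110-130

[16]. Last G., and Penrose M., \textit{Lectures on the Poisson Process}, Cambridge Univ. Press (2017), Cambridge

[17]. Oseledets V.I., A multiplicative ergodic theorem, Trans. Moscow Math. Soc. (19), (1968), p 197-231

[18]. Pinkall U., Springborn B., and Weissmann S., A new doubly discrete analogue of smoke ring flow and the real time simulation of fluid flow, J. Phys. A (40), (2007), p 12563-12576

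[19]. Takeuchi K.A., Takasan K., Busani O., Ferrari P.L., Vasseur R., and De Nardis J., Partial yet definite emergence of the Kardar-Parisi-Zhang class in isotropic spin chains, arXiv:2406.07150 (2024)

[20]. Terng C.-L., and Uhlenbeck K., B\"acklund transformations and loop group actions, Comm. Pure Appl. Math. (53), (2000), p 1-75

\end{document}
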